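\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}

\newcommand{\pref}[1]{\textup{(\ref{#1})}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Bl}{Bl}
\newcommand{\Stk}{\mathbf{Stk}}
\newcommand{\Spc}{\mathbf{Spc}}
\newcommand{\Fl}{\mathbf{Fl}}
\newcommand{\Pf}{\mathbf{Pf}}
\newcommand{\Aff}{\mathbf{Aff}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
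\newcommand{\sO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ip}{\mathfrak{p}}
\newcommand{\im}{\mathfrak{m}}

\begin{document}

\title[Effective descent of algebraic spaces and stacks]
{Effective descent of algebraic spaces and stacks\\ along submersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finitely presented universally subtrusive morphisms are morphisms
of \emph{effective} descent for algebraic spaces, and for algebraic stacks with
affine stabilizers, almost of finite presentation, provided that fiber products
are derived. Among morphisms of finite type between noetherian schemes, this
property characterizes the universal submersions. Over perfect schemes no
derived structure is needed: flat families of finite presentation, and
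separated algebraic spaces perfectly of finite presentation, satisfy effective
descent for the arc-topology.
\end{abstract}

\maketitle

\section*{Introduction}

Most constructions by descent use flat coverings. Many coverings that occur in
practice, such as blow-ups, normalizations and alterations, are only
universally submersive. The geometric objects known to descend along such
coverings have mainly been the \'etale ones, which do not see nilpotent
elements. We show that \'etaleness can be dropped. If the descent datum is given
on the \emph{derived} fiber products, then every algebraic space satisfying the
usual finiteness condition descends.

Descent of \'etale morphisms along submersions goes back to
Grothendieck~\cite[Exp.~IX]{sga1}, and the corresponding topology, the
$h$-topology, to Voevodsky~\cite{voevodsky}. Rydh proved effectiveness for
quasi-compact \'etale algebraic spaces along quasi-compact universally
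subtrusive morphisms~\cite[Thm.~5.17]{rydh}. Bhatt and Mathew obtained descent
for constructible sheaves in the finer arc-topology~\cite{bm}. Descent of
\'etale sheaves along universal submersions, due to Gabber, appears
in~\cite{hs}.

A second line of work concerns modules. Halpern-Leistner and Preygel showed that
almost perfect complexes on noetherian derived schemes satisfy derived
$h$-descent~\cite[Thm.~3.3.1]{hlp}. Chough treats non-noetherian rings, as well
as descent of morphisms into a \emph{given} algebraic space~\cite{chough}. On
perfect schemes, vector bundles and perfect complexes satisfy $v$-descent and
arc-descent~\cite{bs,bm}.

These results do not produce spaces, and the usual passage from modules to
affine morphisms is not available, because affine morphisms do not descend.
Indeed, $\A^2\setminus\{0\}\to\A^2$ becomes affine after blowing up the origin.
To descend a space along a blow-up one has to construct a contraction. In this
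respect the closest earlier result is Artin's theorem on formal
modifications~\cite{artin}.

\subsection*{Effective descent}
An \emph{$h$-covering} is a morphism of derived schemes whose classical
truncation is universally subtrusive and of finite presentation. Let $\Stk(S)$
be the $\infty$-category of derived algebraic stacks with affine stabilizers,
almost of finite presentation over $S$. If $S$ is a classical noetherian scheme,
it contains all quasi-separated algebraic spaces of finite type over $S$. In
Section~\ref{S:descent} we prove the following.
\begin{itemize}
\item For every $h$-covering $S'\to S$, with derived \v{C}ech nerve
$S'_\bullet$, the functor
$$\Stk(S)\longrightarrow \Tot\Stk(S'_\bullet)$$
is an equivalence. The same holds for algebraic spaces, cf.\
Theorem~\pref{T:descent}. There is no hypothesis on $S$, and the objects need
not be flat, separated or polarized.
\item A morphism of finite type between noetherian schemes has this property
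universally if and only if it is universally submersive, cf.\
Corollary~\pref{C:converse}.
\end{itemize}
Neither the finiteness of the covering nor that of the objects can be omitted,
cf.\ Examples~\pref{E:objects} and~\pref{E:covering}. We do not settle whether
the condition on stabilizers is needed.

\subsection*{Perfect schemes}
Derived and ordinary fiber products of perfect $\F_p$-schemes agree. In
Section~\ref{S:perfect} this leads to statements in ordinary algebraic geometry.
The following satisfy effective descent along \emph{all} arc-coverings of
perfect schemes, cf.\ Theorem~\pref{T:arc}:
\begin{itemize}
\item flat and finitely presented algebraic spaces, and more generally such
stacks with affine stabilizers;
\item separated algebraic spaces, perfectly of finite presentation.
\end{itemize}
No finer topology is possible, since arc-coverings are the universally effective
epimorphisms of perfect schemes~\cite{bm}. It follows, for instance, that the
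group $H^2_{\text{\'et}}(S,\mathbb{G}_m)$ of a perfect scheme, torsion or not,
can be computed in the arc-topology, cf.\ Corollary~\pref{C:cohomology}.

\subsection*{Structure theorem and gluing}
The proof has two parts. In Section~\ref{S:structure} we show that
$h$-coverings are generated by flat coverings, nilpotent thickenings and derived
pull-backs of the blow-ups $\Bl_0\A^n\to\A^n$. This builds on Rydh's structure
theorems. Derived blow-ups were used in a similar way for cdh-descent in
$K$-theory by Kerz, Strunk and Tamme~\cite{kst} and by Khan~\cite{khan}.

In Section~\ref{S:gluing} we show that a stack over the base is the same as a
stack over the blow-up and a stack over the center, identified over the
exceptional divisor, cf.\ Theorem~\pref{T:gluing}. The glued stack is a fiber
product of three Weil restrictions along non-flat morphisms. Each of them is a
higher Artin stack, but the higher structure cancels in the fiber product. The
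proof that they are algebraic follows~\cite[Thm.~5.1.1]{hlp}, using the Tannaka
duality of Hall and Rydh~\cite{hr-tannaka}. For Weil restrictions along finite
non-flat morphisms, see also~\cite{hkr}.

\subsection*{Appendices}
Appendix~\ref{S:thickenings} shows that algebraicity is insensitive to
thickenings of the base. Appendix~\ref{S:limit} contains the limit argument that
removes noetherian hypotheses. Both use standard methods.

\subsection*{Terminology and assumptions}
Outside Section~\ref{S:perfect}, rings are simplicial commutative rings, and
schemes, stacks, tensor products and fiber products are derived unless called
\emph{classical}. We write $\tau_mX$ for the result of truncating the structure
sheaf of $X$ to homological degrees $\leq m$, and $X^\cl=\tau_0X$. We say that
$X$ is \emph{$m$-coconnective} if $X=\tau_mX$.

An \emph{Artin stack} is a stack which is $\ell$-geometric for some $\ell$ in
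the sense of~\cite{hag}; affine schemes are $(-1)$-geometric. It is an
\emph{algebraic stack} (resp.\ \emph{algebraic space}) if $X^\cl$ is one in the
classical sense. We abbreviate ``almost of finite presentation'' to \emph{afp}.
A ring map $A\to B$ is afp if and only if $\pi_0A\to\pi_0B$ is finitely presented
and the cotangent complex $L_{B/A}$ is almost perfect. Classical maps of finite
type between noetherian rings are afp, and so are classical flat maps of finite
presentation. An \emph{fppf covering} is a faithfully flat afp morphism. A
\emph{thickening} is a morphism $\Spec A_0\to\Spec A$ such that
$\pi_0A\to\pi_0A_0$ is surjective with nilpotent kernel.


\section{Finitely presented stacks}

In this section, we define the objects to be descended and record which of their
properties can be tested on fibers.

\begin{definition}
For a scheme $S$, let $\Stk(S)$ be the $\infty$-category of algebraic stacks
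$X\to S$ that are locally afp, quasi-compact and quasi-separated, and whose
geometric points have affine stabilizer groups. Let $\Spc(S)$ be the full
subcategory of algebraic spaces. Both are Zariski sheaves in $S$.
\end{definition}

\begin{lemma}\label{L:fibers}
Let $X$ and $Y$ be Artin stacks, locally afp over an affine scheme $T$.
\begin{enumerate}
\item A $T$-morphism $u\colon X\to Y$ is an equivalence if it is so on all
geometric fibers.
\item $X$ is flat over $T$ if and only if its geometric fibers are classical.
\item Let $T'\to T$ be quasi-compact and surjective. If $X_{T'}$ lies in
$\Stk(T')$ (resp.\ $\Spc(T')$), then $X$ lies in $\Stk(T)$ (resp.\ $\Spc(T)$).
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The complex $L_u$ is almost perfect and its fibers vanish, so $L_u=0$. If
$u$ is affine, it is \'etale and bijective on geometric points, hence an
equivalence. In general, the diagonal of $u$ satisfies the same hypothesis and
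has a lower geometric level. By induction $u$ is a monomorphism. It is also
smooth and surjective, hence an equivalence.

(ii) We can assume that $X=\Spec B$. Then $B$ is an almost perfect module over a
polynomial ring over $T$, and the claim is the fiberwise criterion for relative
Tor-amplitude~\cite[\S6.1.4]{sag}.

(iii) Suppose that $X^\cl$ takes values in $m$-truncated spaces on classical
rings, where $m\geq2$ (resp.\ $m\geq1$). The $m$-fold loop space of $X^\cl$ at a
point with values in a classical ring is then a group algebraic space, locally
of finite presentation. Its fibers are trivial by hypothesis. It is therefore
unramified, and its unit section is a surjective open immersion. Thus we can
replace $m$ by $m-1$. By descending induction, $X$ is an algebraic stack (resp.\
space). The stabilizers are affine since this is a condition on geometric
fibers. Finally, quasi-compactness of $X$ and of its diagonals descends along
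quasi-compact surjections.
\end{proof}


\section{Structure theorem for $h$-coverings}\label{S:structure}

In this section, we reduce questions that are local for the $h$-topology to
three kinds of elementary coverings.

\begin{notation}[Blow-up squares]\label{N:square}
Let $T$ be affine and let $f=(f_1,\dots,f_n)\colon T\to\A^n_\Z$ be a morphism,
with $n\geq1$. The \emph{blow-up square} of $f$ is the square on the left below,
obtained by pulling back the square on the right along $f$:
$$\begin{array}{ccc}
E&\longrightarrow&P\\ \downarrow&&\downarrow\\ Z&\longrightarrow&T
\end{array}
\qquad\qquad
\begin{array}{ccc}
\PP^{n-1}_\Z&\longrightarrow&\Bl_0\A^n_\Z\\ \downarrow&&\downarrow\\
\Spec\Z&\overset{0}{\longrightarrow}&\A^n_\Z.
\end{array}$$
Blow-up squares are stable under base change. The schemes $P$, $Z$ and
$E=\PP^{n-1}_Z$ are proper, afp and of Tor-amplitude at most $n$ over $T$. The
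classical scheme $P^\cl$ is given by the equations $f_ix_j=f_jx_i$ in
$\PP^{n-1}_{T^\cl}$. The morphism $P\to T$ is surjective, and is an isomorphism
outside $Z$. Since $E\to Z$ has a section, $Z\to T$ factors through $P$.
\end{notation}

Let $S$ be affine and let $\cR$ be a sieve in $\Aff_{/S}$. We say that an
$S$-scheme $U$ \emph{lies in} $\cR$ if every affine scheme over $U$ does.

\begin{definition}
The sieve $\cR$ is \emph{saturated} if an affine $S$-scheme $T$ lies in $\cR$
whenever one of the following holds.
\begin{itemize}
\item[(S1)] $T$ has an fppf covering $\coprod T_i\to T$ by finitely many members
of $\cR$.
\item[(S2)] There is a thickening $T_0\to T$ with $T_0$ in $\cR$.
\item[(S3)] There is a blow-up square over $T$ with $P$ in $\cR$.
\end{itemize}
\end{definition}

By (S1), lying in a saturated sieve is a Zariski-local condition.

\begin{lemma}\label{L:closed}
Let $\cR$ be saturated and let $T$ be a classical noetherian $S$-scheme. If $T$
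is the set-theoretic union of two closed subschemes lying in $\cR$, then $T$
lies in $\cR$.
\end{lemma}
\begin{proof}
We can assume that $T$ is affine. Let the subschemes be $T_1=V(f_1,\dots,f_r)$
and $T_2=V(g_1,\dots,g_s)$, so that all $f_ig_j$ are nilpotent. Form the blow-up
square of $(f_1,\dots,f_r,g_1,\dots,g_s)$. On the standard chart $U\subseteq P$
belonging to $f_i$ we have equations $g_j=t_jf_i$. Hence $g_j^2=t_jf_ig_j$ is
nilpotent, and $U\times_TT_2\to U$ is a thickening. So $U$ lies in $\cR$ by
(S2). By symmetry all charts lie in $\cR$, and (S3) applies.
\end{proof}

\begin{theorem}\label{T:structure}
Let $S$ be affine. If an $h$-covering $S'\to S$ lies in a saturated sieve $\cR$,
then $S$ lies in $\cR$.
\end{theorem}
\begin{proof}
By (S2) we can assume that $S$ and $S'$ are classical. By
\cite[Cor.~6.5]{rydh}, the morphism $S'\to S$ is the classical pull-back of an
$h$-covering $S'_0\to S_0$, where $S_0$ is affine and of finite type over $\Z$.
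The affine $S_0$-schemes $T$ such that $T\times_{S_0}S$ lies in $\cR$ form a
saturated sieve, and $S'_0$ lies in this sieve by (S2). We can therefore assume
that $S$ is noetherian.

By noetherian induction we can assume that every closed subscheme of $S$ other
than $S$ lies in $\cR$. By (S2) and Lemma~\pref{L:closed}, we can then assume
that $S$ is integral. By flatification~\cite[Prop.~3.6]{rydh}, there is a
non-zero ideal $I=(f_1,\dots,f_n)$ such that the strict transform of $S'$ is an
fppf covering of $\Bl_IS$. Thus $\Bl_IS$ lies in $\cR$, and so does $V(I)$.

Form the blow-up square of $(f_1,\dots,f_n)$. The scheme $P^\cl$ is the
set-theoretic union of its closed subschemes $\Bl_IS$ and $\PP^{n-1}_{V(I)}$, so
it lies in $\cR$ by Lemma~\pref{L:closed}. We conclude by (S2) and (S3).
\end{proof}

\begin{definition}\label{D:excisive}
A presheaf $F$ of spaces or $\infty$-categories on $\Aff_{/S}$ is
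\emph{excisive} if it has the following properties.
\begin{itemize}
\item[(E1)] $F$ is an fppf sheaf. In particular it extends to all $S$-schemes.
\item[(E2)] $F$ is nilcomplete and infinitesimally cohesive. That is,
$F(A)=\varprojlim_mF(\tau_mA)$ for every $A$, and
$F(A_1\times_{A_0}A_2)=F(A_1)\times_{F(A_0)}F(A_2)$ whenever both
$\Spec A_0\to\Spec A_i$ are thickenings.
\item[(E3)] $F(T)=F(P)\times_{F(E)}F(Z)$ for every blow-up square over an affine
$S$-scheme $T$.
\end{itemize}
\end{definition}

Each condition is stable under limits of presheaves. Each is also stable under
direct images $(f_*F)(T)=F(T\times_SS')$ along affine morphisms
$f\colon S'\to S$. Artin stacks satisfy (E2)~\cite{lurie-thesis}. By a theorem
of To\"en~\cite{toen} they satisfy (E1), and an fppf sheaf that becomes an Artin
stack after an fppf covering of the base is an Artin stack.

\begin{corollary}\label{C:excisive}
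An excisive presheaf $F$ on $\Aff_{/S}$ satisfies descent along every
$h$-covering $S'\to S$ of affine schemes.
\end{corollary}
\begin{proof}
The presheaf $F'(T)=\Tot F(T\times_SS'_\bullet)$ is excisive. Let $\cR$ be the
sieve of those $T$ such that $F\to F'$ is an equivalence on all of $\Aff_{/T}$.
It contains $S'$, since the \v{C}ech nerve splits over $S'$. It satisfies (S1)
by (E1), and (S2) by Lemma~\pref{L:rigid}. If $P$ lies in $\cR$ then so do $E$
and $Z$, so (S3) follows from (E3). Now apply Theorem~\pref{T:structure}.
\end{proof}


\section{Gluing along blow-ups}\label{S:gluing}

In this section, we show that $\Stk$ takes blow-up squares to cartesian squares.
For $p\colon W\to T$ and a stack $Y$ over $W$, the \emph{Weil restriction}
$p_*Y$ is the presheaf $U\mapsto\Map_W(W\times_TU,Y)$ on $\Aff_{/T}$.

We use the following fact from deformation theory. For $j\geq1$, the scheme
$\tau_jV$ is functorially a square-zero extension of $\tau_{j-1}V$ by
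$(\pi_j\sO_V)[j]$. The extensions of a morphism $y\colon\tau_{j-1}V\to Y$ to
$\tau_jV$ are therefore the null-homotopies of a natural obstruction in
\begin{equation}\label{E:obstruction}
\Map\bigl(y^*L_Y,(\pi_j\sO_V)[j+1]\bigr).\tag{$*$}
\end{equation}
For morphisms over a base, $L_Y$ is the relative cotangent complex.

\begin{lemma}\label{L:gaga}
Let $(R,\im)$ be a classical complete noetherian local ring. Let $V$ be a proper
afp $R$-scheme which is $n$-coconnective for some $n$, and let $Y\in\Stk(\Z)$.
Then
$$\Map(V,Y)\to\varprojlim_i\Map(V\otimes_RR/\im^i,Y)$$
is an equivalence.
\end{lemma}
\begin{proof}
First let $V$ be classical. The colimit of the $V\otimes_RR/\im^i$ is the formal
completion of $V$, which is also the colimit of their classical
truncations~\cite[\S2.1]{hlp}. By~\cite[Thm.~1.1]{hr-tannaka}, morphisms from an
excellent scheme to a noetherian algebraic stack with affine stabilizers
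correspond to right exact tensor functors between the categories of coherent
sheaves. The claim thus follows from Grothendieck's existence theorem.

In general we argue by induction along the $\tau_jV$. Put $N=\pi_j\sO_V$.
By~\eqref{E:obstruction}, the inductive step amounts to the assertion that
$$\mathrm{RHom}(y^*L_Y,N)\to
\varprojlim_i\mathrm{RHom}(y^*L_Y,N\otimes_RR/\im^i)$$
is an equivalence. As $y^*L_Y$ is almost perfect and $N$ is coherent, this is
the theorem on formal functions.
\end{proof}

\begin{proposition}[{cf.\ \cite[Thm.~5.1.1]{hlp}}]\label{P:weil}
Let $p\colon W\to T$ be one of the morphisms $P\to T$, $E\to T$, $Z\to T$ in a
blow-up square, and let $Y\in\Stk(W)$. Then $p_*Y$ is an Artin stack, locally
afp over $T$.
\end{proposition}
\begin{proof}
The presheaf $p_*Y$ inherits (E1) and (E2) from $Y$. The morphism $p$ is a
pull-back of a projective morphism between smooth $\Z$-schemes, so it has an
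invertible dualizing complex $\omega$. By duality, $p_*(-\otimes\omega)$ is left
adjoint to $p^*$, compatibly with base change. Hence $p_*Y$ has a cotangent
complex over $T$. Its value at a section $y$ is $p_*(y^*L_{Y/W}\otimes\omega)$,
which is almost perfect.

An \'etale sheaf satisfying (E2) and having a cotangent complex is an Artin
stack as soon as its restriction to classical rings is
one~\cite[Thm.~C.0.9]{hag}. It is thus enough to show that this restriction is a
classical Artin stack, locally of finite presentation. In particular, we can
assume that $T$ is classical. If $R$ is classical then $W_R$ is
$n$-coconnective, so the restriction only depends on $\tau_nY\to W$. The blow-up
square is defined over a finitely generated ring. By
Proposition~\pref{P:limit}, we can therefore assume that $T$ is of finite type
over $\Z$.

We now apply the Artin--Lurie representability
theorem~\cite[Thm.~7.1.6]{lurie-thesis}. Besides the properties already
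established, it requires the following.
\begin{itemize}
\item $p_*Y$ commutes with filtered colimits of $m$-truncated rings, for every
$m$. This holds because $Y$ is afp, $W$ is quasi-compact and separated, and
$W_R$ is $(m+n)$-coconnective when $R$ is $m$-truncated.
\item The values of $p_*Y$ on classical rings are uniformly truncated. They are
$(n+1)$-truncated, since $W_R$ is then $n$-coconnective.
\item $(p_*Y)(R)=\varprojlim_i(p_*Y)(R/\im^i)$ for every classical complete
noetherian local ring $R$. This follows from Lemma~\pref{L:gaga}, applied with
$V=W_R$ to the two targets $Y$ and $W$.\qedhere
\end{itemize}
\end{proof}

A \emph{gluing datum} on a blow-up square is an object of
$\Stk(P)\times_{\Stk(E)}\Stk(Z)$. It consists of stacks $Y_P$ and $Y_Z$ with a
common pull-back $Y_E$. To it we associate the presheaf $M$ on $\Aff_{/T}$ given
by
$$M(U)=Y_P(P_U)\times_{Y_E(E_U)}Y_Z(Z_U),$$
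where $Y_W(W_U)$ stands for $\Map_W(W\times_TU,Y_W)$. Its formation commutes
with base change on $T$. There are evaluation maps $M_P\to Y_P$ and
$M_Z\to Y_Z$.

\begin{lemma}\label{L:field}
Let $T=\Spec k$ for a field $k$, and let $f=0$. Let $Y$ be the pull-back of
$Y_Z$ to $Z^\cl=\Spec k$. Then restriction to $Z^\cl$ is an equivalence
$M\to Y$.
\end{lemma}
\begin{proof}
For a $k$-algebra $R$, put
$$M_j(R)=Y_P(\tau_jP\otimes_kR)\times_{Y_E(\tau_jE\otimes_kR)}
Y_Z(\tau_jZ\otimes_kR).$$
Then $M_n=M$. Since $E^\cl=P^\cl=\PP^{n-1}_k$, we have $M_0=Y$. We show that
$M_j\to M_{j-1}$ is an equivalence for $j\geq1$.

Fix a point of $M_{j-1}(R)$, with image $y\in Y(R)$. The gluing datum identifies
the restrictions of the three cotangent complexes to $P^\cl\otimes R$,
$E^\cl\otimes R$ and $Z^\cl\otimes R$ with the pull-backs of $y^*L_{Y/k}$.
By~\eqref{E:obstruction}, the fiber of $M_j(R)$ over our point is the space of
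null-homotopies of an element of $\Map_R(y^*L_{Y/k},R\otimes_kK_j[j+1])$, where
$$K_j=R\Gamma(P^\cl,\pi_j\sO_P)\times_{R\Gamma(E^\cl,\pi_j\sO_E)}\pi_j\sO_Z.$$
It remains to see that $K_j=0$. As $E=\PP^{n-1}_Z$, the map
$\pi_j\sO_Z\to R\Gamma(E^\cl,\pi_j\sO_E)$ is an equivalence. The blow-up
$\Bl_0\A^n$ is the zero scheme of the tautological regular section of
$Q=\sO^n/\sO(-1)$ on $\A^n\times\PP^{n-1}$. Thus $P$ is the derived zero scheme
of the zero section of $Q$ on $\PP^{n-1}_k$, and
$$\pi_j\sO_P=\textstyle\bigwedge^jQ^\vee=\Omega^j_{\PP^{n-1}}(j).$$
For $j\geq1$ this sheaf has no cohomology, by Bott's formula.
\end{proof}

\begin{theorem}\label{T:gluing}
For every blow-up square, the functor
$$\Stk(T)\to\Stk(P)\times_{\Stk(E)}\Stk(Z)$$
is an equivalence. Its inverse takes a gluing datum to the presheaf $M$.
\end{theorem}
\begin{proof}
By Proposition~\pref{P:weil}, $M$ is an Artin stack, locally afp over $T$. We
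claim that the evaluation maps are equivalences. By Lemma~\pref{L:fibers}~(i),
this can be checked over each geometric point of $P$ and of $Z$. We can thus
assume that $T=\Spec k$ and consider only $k$-points. If $f\neq0$, then $P=T$
and $E=Z=\emptyset$, and the claim is clear. If $f=0$, then every $k$-point of
$P$ lies in $E^\cl$. The fiber of $Y_P$ or $Y_Z$ at a $k$-point is then $Y$, and
evaluation is the equivalence of Lemma~\pref{L:field}.

It follows from Lemma~\pref{L:fibers}~(iii) that $M\in\Stk(T)$. By
construction, the functor $M$ is right adjoint to the functor in the theorem,
and we have just shown that the counit is an equivalence. The left adjoint is
conservative by Lemma~\pref{L:fibers}~(i). Hence the unit is an equivalence too.
\end{proof}

\begin{corollary}\label{C:stacks-excisive}
If $S$ is affine, then every $X\in\Stk(S)$ is excisive.
\end{corollary}
\begin{proof}
Condition (E3) holds because the unit $X_T\to M$ is an equivalence.
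\end{proof}

\begin{remark}
If $T$ is classical and $f$ is a regular sequence, then the blow-up square is
the classical one. For flat families, Theorem~\pref{T:gluing} is then a
statement of ordinary algebraic geometry. For example, a flat finitely presented
algebraic space over $\Bl_ZT$ comes from $T$ as soon as its restriction to the
exceptional divisor comes from $Z$.
\end{remark}


\section{Effective descent of algebraic spaces and stacks}\label{S:descent}

In this section, we prove the main theorem and show that its finiteness
hypotheses are needed. We first show that algebraicity is $h$-local on the base.

\begin{theorem}\label{T:local}
Let $S$ be affine, let $X$ be an excisive presheaf of spaces on $\Aff_{/S}$, and
let $S'\to S$ be an $h$-covering. If $X_{S'}\in\Stk(S')$, then $X\in\Stk(S)$.
\end{theorem}
\begin{proof}
By Theorem~\pref{T:structure}, it is enough to show that the sieve of those $T$
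with $X_T\in\Stk(T)$ is saturated. In the situation of (S1), $X_T$ is a locally
afp Artin stack by To\"en's theorem. In the situation of (S2), the same holds by
Proposition~\pref{P:thickening}. In both cases Lemma~\pref{L:fibers}~(iii) gives
$X_T\in\Stk(T)$.

In the situation of (S3) we have $X_P\in\Stk(P)$. As $Z\to T$ factors through
$P$, we also have $X_Z\in\Stk(Z)$. By (E3), $X_T$ is the presheaf $M$ associated
to the gluing datum $(X_P,X_Z)$. It lies in $\Stk(T)$ by
Theorem~\pref{T:gluing}.
\end{proof}

\begin{theorem}\label{T:descent}
Let $S'\to S$ be an $h$-covering of schemes, with \v{C}ech nerve $S'_\bullet$.
Then the functors
$$\Stk(S)\to\Tot\Stk(S'_\bullet)\qquad\text{and}\qquad
\Spc(S)\to\Tot\Spc(S'_\bullet)$$
are equivalences. The same holds for the subcategories of flat, of smooth and of
\'etale objects, and for those of separated and of proper algebraic spaces.
\end{theorem}
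\begin{proof}
By Zariski descent we can assume that $S$ and $S'$ are affine. Let
$X,Y\in\Stk(S)$. By Corollaries~\pref{C:stacks-excisive}
and~\pref{C:excisive}, we have $Y(U)=\Tot Y(U\times_SS'_\bullet)$ for every
affine $S$-scheme $U$. Taking the limit over all $U\to X$ shows that the first
functor is fully faithful.

Let $X_\bullet$ be an object of $\Tot\Stk(S'_\bullet)$ and let
$f_j\colon S'_j\to S$ be the structure morphisms. Put
$$X=\Tot f_{\bullet*}X_\bullet.$$
Each $X_j$ is excisive by Corollary~\pref{C:stacks-excisive}, so $X$ is
excisive. The descent datum $X_\bullet$ is the same as a presheaf on the sieve
generated by $S'$, and $X$ is the right Kan extension of this presheaf to
$\Aff_{/S}$. Therefore $X\times_SS'_\bullet\simeq X_\bullet$. By
Theorem~\pref{T:local} we have $X\in\Stk(S)$, so the datum is effective.

It remains to see that the listed properties pass from $X_{S'}$ to $X$. For
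being an algebraic space and for flatness this is Lemma~\pref{L:fibers}. A flat
afp morphism is smooth or \'etale if its geometric fibers are. Separatedness and
universal closedness descend along universal
submersions~\cite[Prop.~1.7]{rydh}.
\end{proof}

\begin{remark}
\'Etale spaces over $T$ and over $T^\cl$ form equivalent categories. For \'etale
objects, derived and classical descent data thus agree, and
Theorem~\pref{T:descent} specializes to the finitely presented case
of~\cite[Thm.~5.17]{rydh}. For other objects the derived structure is essential.
The classical \v{C}ech nerve of $\Spec k\to\Spec k[\epsilon]/(\epsilon^2)$ is
constant and retains no information about deformations.
\end{remark}

\begin{corollary}\label{C:converse}
Let $f\colon S'\to S$ be a morphism of finite type between classical noetherian
schemes. The following are equivalent.
\begin{enumerate}
\item $f$ is universally submersive.
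\item Every base change of $f$ is of effective descent for $\Stk$.
\item Every base change of $f$ is of effective descent for $\Spc$.
\end{enumerate}
\end{corollary}
\begin{proof}
By~\cite[Thm.~2.8]{rydh}, (i) holds if and only if $f$ is an $h$-covering, and
it can be tested over discrete valuation rings. So (i) implies (ii) and (iii).

Assume (ii) or (iii). Base change to fields shows that $f$ is surjective. If (i)
fails, there is a morphism $T\to S$ from the spectrum of a discrete valuation
ring such that the special fiber of $S'_T\to T$ is an open subset. The
corresponding open subscheme has a descent datum. If it descends to $V\to T$,
then the generic fiber of $V$ is empty and the special fiber is a reduced point.
By Lemma~\pref{L:fibers}~(ii), $V\to T$ is flat and hence open, which is absurd.
\end{proof}

For descent of morphisms, no condition on the stabilizers is needed.

\begin{corollary}
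Let $S$ be affine and let $Y\to S$ be a quasi-separated algebraic stack, locally
afp. Then $Y(S)=\Tot Y(S'_\bullet)$ for every $h$-covering $S'\to S$.
\end{corollary}
\begin{proof}
The map is fully faithful by Theorem~\pref{T:descent}, since the spaces of
isomorphisms between points of $Y$ lie in $\Spc$. Given a point of
$\Tot Y(S'_\bullet)$, choose an affine scheme $U$ and a smooth morphism $U\to Y$
whose image contains that of $S'$. The spaces $U\times_YS'_\bullet$ descend to a
smooth surjection $V\to S$, and their maps to $U$ descend to a map $V\to U$. Our
point thus comes from $Y(V)$ after pull-back to $V$. As $V\to S$ has sections
\'etale-locally, it comes from $Y(S)$ by full faithfulness and \'etale descent.
\end{proof}

\begin{example}[Finiteness of the objects]\label{E:objects}
Let $\pi\colon P\to T=\A^2_k$ be the blow-up of the origin, and let
$N=R\Gamma_{\{0\}}(\sO_T)[1]$. This complex is concentrated in cohomological
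degree $1$, whereas $\pi^*N=R\Gamma_E(\sO_P)[1]$ is a sheaf. The trivial
square-zero extension $X'$ of $P$ by $\pi^*N$ is thus a scheme, and it has a
descent datum. Suppose that it descends to an algebraic space $X$. Then
$X^\cl\to T$ is a separated universal homeomorphism, so $X$ is
affine~\cite[Cor.~5.22]{rydh}. But $R\pi_*\sO_P=\sO_T$, so
$R\Gamma(X,\sO)=R\Gamma(X',\sO)=\sO(T)\oplus N$ has cohomology in degree $1$.
This is a contradiction.
\end{example}

\begin{example}[Finiteness of the covering]\label{E:covering}
Let $V=\F_p[t^{1/p^\infty}]$ and $A=V/(t)$. The morphism
$\Spec\F_p\to\Spec A$ is a quasi-compact universal homeomorphism. Since
$\F_p\otimes_V\F_p=\F_p$, it has the same \v{C}ech nerve as the $h$-covering
$\Spec\F_p\to\Spec A'$, where $A'=A\otimes_V\F_p$. Its category of descent data
is therefore $\Stk(A')$. The functor $\Stk(A)\to\Stk(A')$ is not faithful on
sections of $\A^1$, because $\pi_0A'=\F_p$.
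\end{example}

\begin{question}
Does Theorem~\pref{T:descent} hold for algebraic stacks with non-affine
stabilizers, for instance for gerbes banded by an abelian scheme?
\end{question}


\section{Arc-descent on perfect schemes}\label{S:perfect}

In this section, schemes and stacks are classical and of characteristic $p$,
except for blow-up squares, which remain derived. We write $S_\perf$ for the
perfection of $S$. Derived tensor products of perfect rings are classical and
perfect~\cite[Lem.~3.16]{bs}. A morphism of quasi-compact and quasi-separated
schemes is an \emph{arc-covering} if every point of the target with values in a
valuation ring of rank at most one lifts after an extension of valuation
rings~\cite{bm}.

\begin{notation}\label{N:perfect}
Let $S$ be a quasi-compact and quasi-separated $\F_p$-scheme. We let $\Fl(S)$ be
the $2$-category of flat and finitely presented algebraic stacks over $S_\perf$
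with affine stabilizers. These are the flat objects of $\Stk(S_\perf)$. We let
$\Pf(S)$ be the category of perfections of separated, finitely presented
algebraic spaces over $S_\perf$, cf.~\cite[\S3]{bs} and~\cite[App.~A]{zhu}.

Both functors are \emph{finitary}: they take cofiltered limits with affine
transition maps to colimits. This follows from~\cite[App.~B]{rydh-approx}, and
from~\cite[Thm.~2.8]{hr-groups} for the stabilizers.

A separated perfect algebraic space $X$ over $S_\perf$ lies in $\Pf(S)$ if it
has an \'etale covering by an affine object of $\Pf(S)$. Indeed,
$X=\varprojlim X_\lambda$ with $X_\lambda\in\Pf(S)$ and affine transition
maps~\cite{rydh-approx}. By the hypothesis, the identity of $X$ factors through
some $X_\lambda$. So $X$ is the equalizer of two endomorphisms of $X_\lambda$.

We regard $\Fl$ and $\Pf$ as presheaves on derived affine $\F_p$-schemes by
composing with classical truncation. They then invert thickenings and satisfy
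(E2) trivially.
\end{notation}

\begin{proposition}\label{P:flat}
The presheaf $\Fl$ is excisive.
\end{proposition}
\begin{proof}
We can assume that the base $T$ is perfect. If $T'\to T$ is an fppf covering,
then $T'_\perf$ is the limit of the Frobenius twists of $T'$, which are again
fppf coverings of $T$. Totalizations of $2$-categories commute with filtered
colimits, so (E1) follows from fppf descent.

For (E3), let $(E_b,P_b,Z_b)$ be the blow-up square of
$(f_1^{1/p^b},\dots,f_n^{1/p^b})$. The Frobenius of the universal square over
$\F_p$ makes these squares into an inverse system over $T$ with affine
transition maps. All its terms are $n$-coconnective. The limit
$(E_\infty,P_\infty,Z_\infty)$ is the derived pull-back of the perfection of the
universal square along $T\to\A^n_\perf$. It is therefore the perfection of the
classical truncation of the square of $f$.

Let $X,Y\in\Fl(T)$. For finite $b$, Theorem~\pref{T:gluing} gives
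$$\Map_T(X,Y)=\Map_T(X_{P_b},Y)\times_{\Map_T(X_{E_b},Y)}\Map_T(X_{Z_b},Y).$$
The sources are $n$-coconnective because $X$ is flat, and $Y$ is afp. The
formula thus persists for $b=\infty$, which is full faithfulness.

Now take a flat gluing datum on
$D_\infty=(P_\infty\leftarrow E_\infty\to Z_\infty)$. By classical
approximation, it is the pull-back of a flat gluing datum along a map from
$D_\infty$ to a diagram $D$ of schemes of finite type over $\F_p$. These schemes
are afp over $\F_p$, and a space of maps between such diagrams is a finite limit
of mapping spaces. Hence $D_\infty\to D$ factors through
$(P_b\leftarrow E_b\to Z_b)$ for some $b$. We obtain a flat gluing datum on this
blow-up square. It comes from some $X\in\Stk(T)$ by Theorem~\pref{T:gluing}, and
$X$ is flat by Lemma~\pref{L:fibers}~(ii).
\end{proof}

A descent datum on an object of $\Pf$ need not come from a descent datum on a
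finitely presented model. In place of Theorem~\pref{T:gluing} we use the
following result. The use of Frobenius to verify its hypotheses is familiar from
the work of Artin and of Keel~\cite{keel}.

\begin{theorem}[{\cite[Cor.~6.10]{artin}}]\label{T:artin}
Let $X'$ and $Y$ be separated algebraic spaces of finite type over a field. Let
$Y'\subseteq X'$ be a closed subspace with locally principal ideal $J$, and let
$g\colon Y'\to Y$ be proper and surjective. Assume that
\begin{enumerate}
\item $R^1g_*(\mathcal{F}\otimes(J/J^2)^{\otimes j})=0$ for every coherent
$\mathcal{F}$ on $Y'$ and $j\gg0$;
\item $g_*(\sO_{X'}/J^j)\to g_*\sO_{Y'}$ is surjective for every $j\geq1$.
\end{enumerate}
Then $g$ extends to a proper morphism $X'\to X$, where $X$ contains $Y$ as a
closed subspace and $X'\setminus Y'\to X\setminus Y$ is an isomorphism.
\end{theorem}

\begin{proposition}\label{P:pfp}
The presheaf $\Pf$ is excisive.
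\end{proposition}
\begin{proof}
Morphisms to algebraic spaces descend along quasi-compact universally subtrusive
morphisms of perfect algebraic spaces~\cite[Thm.~7.4]{rydh}. In particular, if a
proper surjection $X'\to X$ is an isomorphism outside a closed subspace $Y$ with
preimage $Y'$, then $X_\perf$ is the push-out of $X'_\perf$ and $Y_\perf$ along
$Y'_\perf$. So only effectiveness has to be proved. As $\Pf$ is finitary, we can
assume that the base $T$ is of finite type over $\F_p$. We use twice that a
separated universal homeomorphism of perfect algebraic spaces is an isomorphism,
cf.~\cite[Cor.~5.22]{rydh}.

(E1) Zariski descent is clear. By~\cite[Rem.~8.3, Thm.~8.4]{rydh}, it is then
enough to treat a finite surjection $T'\to T$. Let $X'$ be a reduced model, of
finite type over $T'$, of an object with a descent datum. The datum defines a
finite set-theoretic equivalence relation on $X'$ over $T$. Each equivalence
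class maps bijectively onto a geometric fiber of $T'\to T$. By Koll\'ar's
theorem~\cite[Thm.~6]{kollar}, the relation has a geometric quotient. This is a
finite surjection $X'\to X$ over $T$ whose geometric fibers are the equivalence
classes. Then $X$ is separated and of finite type, and $X'\to X\times_TT'$ is
finite and bijective on geometric points. It thus induces an isomorphism of
perfections. It respects the descent data because it does so on geometric
points.

(E3) Choose models of finite type, $X'\to P^\cl$ and $Y\to Z^\cl$, of a gluing
datum. Let $I\subseteq\sO_{X'}$ be the ideal of the preimage of $E$. It is a
quotient of the pull-back of $\sO(1)$. Put $Y'_m=V(I^m)$. The datum is an
isomorphism $(Y'_1)_\perf\cong(Y\times\PP^{n-1})_\perf$. Up to a power of
Frobenius, the first projection comes from a morphism $g_1\colon Y'_1\to Y$. The
resulting morphism $Y'_1\to Y\times\PP^{n-1}$ is finite. So $g_1$ is proper and
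$\sO(1)$ is $g_1$-ample.

We have $I^j/I^{j+1}=(\sO_{Y'_1}/K_j)(j)$ for an increasing, hence stationary,
sequence of ideals $K_j$. By Serre vanishing, there is an $m$ such that
$R^1g_{1*}(I^j/I^{j+1})=0$ for all $j\geq m$. After composition with a power of
the Frobenius of $Y$, the morphism $g_1$ extends to $g\colon Y'_m\to Y$, and the
vanishing still holds for $g$. It gives condition (ii) of
Theorem~\pref{T:artin} for $J=I^m$. Condition (i) is again Serre vanishing.

Let $X'\to X$ be the contraction. As it is proper and surjective, $X$ is
separated and of finite type over $\F_p$. Identify $Y_\perf$ with the given
object of $\Pf(Z)$ in such a way that $g_\perf$ is the projection. The push-out
property gives a morphism $X_\perf\to T_\perf$. The induced morphisms
$$X'_\perf\to X_\perf\times_{T_\perf}P^\cl_\perf\qquad\text{and}\qquad
Y_\perf\to X_\perf\times_{T_\perf}Z^\cl_\perf$$
are separated, universally closed and bijective on geometric points. They are
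thus isomorphisms, and $X_\perf$ induces the gluing datum.
\end{proof}

\begin{lemma}\label{L:valuation}
Let $V$ be a perfect valuation ring and let $\ip\subset V$ be a prime ideal. For
$F=\Fl$ and for $F=\Pf$ we have
$$F(V)=F(V/\ip)\times_{F(\kappa(\ip))}F(V_\ip).$$
\end{lemma}
\begin{proof}
Let $X_1\in F(V/\ip)$ and $X_2\in F(V_\ip)$ have the common fiber $X_0$ over
$\kappa(\ip)$. Then $X_0\to X_1$ is affine and $X_0\to X_2$ is a closed
immersion. By~\cite[Thm.~1.8]{ahhr}, the push-out $X$ exists among
quasi-separated algebraic stacks, it is an algebraic space if the $X_i$ are, and
it is a geometric push-out. In particular, a smooth chart $\Spec B\to X$ has
affine preimages $\Spec B_i$ in the $X_i$, and $B=B_1\times_{B_0}B_2$. For $\Pf$
we use \'etale charts.

We have $s\ip=\ip$ for every $s\in V\setminus\ip$. It follows that $B_\ip=B_2$
and that the kernel $\ip B_2$ of $B\to B_1$ equals $\ip B$. Thus $X$ restricts
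to $X_1$ and $X_2$. In particular, $X$ is quasi-compact with affine stabilizers.
The same identity shows that a $V$-module $Q$ with $Q_\ip=0$ has $\ip Q=0$. So
$Q=0$ if moreover $Q/\ip Q=0$.

For $\Fl$, choose finitely many elements of $B$ which generate both $B_1$ and
$B_2$. By the last remark, applied to the cokernel of $V[x_1,\dots,x_N]\to B$,
they generate $B$. The ring $B\subseteq B_2$ is torsion-free. It is thus flat
over $V$, and finitely presented by~\cite[I, Cor.~3.4.7]{rg}. Hence
$X\in\Fl(V)$.

For $\Pf$, the same argument gives a surjection $V[x_1,\dots,x_N]_\perf\to B$.
The morphism $\Spec(V/\ip\times V_\ip)\to\Spec V$ is quasi-compact and
universally submersive, cf.~\cite[Ex.~5.24]{rydh}. The closed subset $\Spec B$
of $\A^N_V$ becomes constructible after this base change, so it is
constructible. Thus $B$ is the perfection of a finitely presented algebra. Also
$X$ is separated by~\cite[Prop.~1.7]{rydh}. Hence $X\in\Pf(V)$.

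The push-out is left adjoint to restriction, and we have shown that the unit is
an equivalence. It remains to note that restriction is conservative. For $\Fl$
this is Lemma~\pref{L:fibers}~(i). For $\Pf$ it holds because being a universal
homeomorphism descends along universal submersions.
\end{proof}

\begin{theorem}\label{T:arc}
The presheaves $\Fl$ and $\Pf$ are sheaves for the arc-topology. That is, every
arc-covering of quasi-compact and quasi-separated perfect schemes is a morphism
of effective descent for
\begin{enumerate}
\item flat and finitely presented algebraic stacks with affine stabilizers, and
for the algebraic spaces among them;
\item separated algebraic spaces, perfectly of finite presentation.
\end{enumerate}
\end{theorem}
\begin{proof}
Both presheaves satisfy $h$-descent, by Propositions~\pref{P:flat}
and~\pref{P:pfp} and Corollary~\pref{C:excisive}. They are finitary with
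truncated values, and a universally subtrusive morphism of affine schemes is a
cofiltered limit of $h$-coverings. They therefore satisfy $v$-descent. By the
criterion of Bhatt and Mathew~\cite[Thm.~4.1]{bm}, a finitary $v$-sheaf of
truncated spaces is an arc-sheaf if it satisfies the conclusion of
Lemma~\pref{L:valuation} for valuation rings with algebraically closed fraction
field. We apply this to the groupoids of objects and of arrows of $\Fl$ and
$\Pf$. The assertion on algebraic spaces in (i) follows from
Lemma~\pref{L:fibers}~(iii).
\end{proof}

In the next statement, arc-cohomology is taken on the site of perfect
$S$-schemes, with the usual bound on cardinalities.

\begin{corollary}\label{C:cohomology}
Let $S$ be a quasi-compact and quasi-separated perfect scheme. Let $G$ be a
commutative group algebraic space, flat and finitely presented over $S$. Then
$$H^i_{\mathrm{fppf}}(S,G)=H^i_{\mathrm{arc}}(S,G)$$
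for $i\leq1$, and also for $i=2$ if $G$ has affine fibers.
\end{corollary}
\begin{proof}
A $G$-torsor is an object $X$ of $\Fl$, surjective over the base, with an action
such that $G\times X\to X\times X$ is an isomorphism. By Theorem~\pref{T:arc},
fppf torsors form an arc-stack on perfect schemes. They are locally trivial with
automorphism group $G$, so this is the classifying stack of $G$ for the
arc-topology. If $G$ has affine fibers, then $BG$ is a group object of $\Fl(S)$.
The same argument then applies to $BG$-torsors, that is, to $G$-gerbes.
\end{proof}


\appendix
\section{Thickenings}\label{S:thickenings}

In this section, we fix a thickening $T_0\to T=\Spec A$ and put
$A_0=\pi_0\sO(T_0)$. There is a tower $A\to\dots\to A_1\to A_0$ of square-zero
extensions such that the connectivity of $A\to A_j$ tends to infinity: take the
quotients of $\pi_0A$ by the powers of the kernel, followed by the Postnikov
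tower. Thus
$$A_{j+1}=A_j\times_{C_j}A_j,\qquad C_j=A_j\oplus N_j[1],$$
where $N_j$ is connective and the two maps $d,d'\colon A_j\to C_j$ are sections
of $C_j\to A_j$.

\begin{lemma}\label{L:rigid}
Let $F\to F'$ be a map of presheaves on $\Aff_{/T}$ satisfying \textup{(E2)}. If
it is an equivalence on $\Aff_{/T_0}$, then it is an equivalence.
\end{lemma}
\begin{proof}
For an $A$-algebra $B$, the ring $B\otimes_AA_{j+1}$ is a fiber product as in
(E2) of three $A_j$-algebras. By induction, the map is an equivalence on
$A_j$-algebras for every $j$. By nilcompleteness,
$F(B)=\varprojlim_jF(B\otimes_AA_j)$, and likewise for $F'$.
\end{proof}

\begin{proposition}\label{P:thickening}
Let $X$ be an \'etale sheaf on $\Aff_{/T}$ satisfying \textup{(E2)}. If
$X_{T_0}$ is an Artin stack (resp.\ a locally afp Artin stack), then so is $X$.
\end{proposition}
\begin{proof}
Being almost perfect can be checked after base change along a thickening, for
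connective modules~\cite[Prop.~2.7.3.2]{sag}. The same therefore holds for being
afp and for being smooth. In particular, only the first assertion needs proof.

Put $X_j=X\otimes_AA_j$ and $X_\infty=X$, and let $X_0$ be $\ell$-geometric. We
show that $X_j$ is $\ell$-geometric, by induction on $\ell$ and then on
$j\leq\infty$. Along the way we lift each member $U_0\to X_0$ of a smooth affine
atlas to compatible smooth morphisms $U_j=\Spec B_j\to X_j$. If $\ell=-1$ we
take $U_0=X_0$.

Suppose that $U_j$ is given. The affine schemes $d^*U_j$ and $d'^*U_j$ are
smooth over $X\otimes_AC_j$, and both restrict to $U_j$ over $A_j$. As
$U_j\to d^*U_j$ is a square-zero extension, smoothness lets us extend the
identity of $U_j$ to a morphism $d^*U_j\to d'^*U_j$ over $X\otimes_AC_j$. This
is an equivalence by Nakayama's lemma. Let $D$ be the common coordinate ring and
put $B_{j+1}=B_j\times_DB_j$. By Milnor patching~\cite[Thm.~16.2.0.2]{sag}, we
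have $B_{j+1}\otimes_{A_{j+1}}A_j=B_j$. Condition (E2) gives a morphism
$U_{j+1}\to X_{j+1}$. For $j=\infty$, put $B_\infty=\varprojlim B_j$. Then
$B_\infty\otimes_AA_j=B_j$, and nilcompleteness gives $U_\infty\to X$.

It remains to see, at each stage, that $X_j$ is $\ell$-geometric with atlas
$\{U_j\}$. If $\ell=-1$, then $U_j\to X_j$ is an equivalence by
Lemma~\pref{L:rigid}. If $\ell\geq0$ and $V,V'$ are affine schemes over $X_j$,
then $V\times_{X_j}V'$ is $(\ell-1)$-geometric, by the induction on $\ell$
applied over the base $V\times_{A_j}V'$. The morphisms $U_j\to X_j$ are then
smooth and jointly surjective, because they are so over $A_0$.
\end{proof}


\section{Passage to the limit}\label{S:limit}

In this section, $A$ is a classical ring, written as the filtered union of
subrings $A_\lambda$ of finite type over $\Z$. An afp stack over $A$ need not be
defined over any $A_\lambda$, but each of its truncations is, in the following
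sense.

\begin{proposition}\label{P:limit}
Let $W_0$ be a separated afp scheme over some $A_0$ in this system, with base
changes $W_\lambda$ and $W$. Let $Y\in\Stk(W)$ and $m\geq0$. Then there are an
index $\lambda$, a stack $Y_\lambda\in\Stk(W_\lambda)$ and an equivalence
$\tau_m(Y_\lambda\otimes_{A_\lambda}A)\simeq\tau_mY$ over $W$.
\end{proposition}
\begin{proof}
Let $\cC_\ell(A)$ be the $\infty$-category of $m$-coconnective $\ell$-geometric
stacks over $A$ that are quasi-compact, have quasi-compact iterated diagonals,
and commute with filtered colimits of $m$-truncated $A$-algebras. Base change
and finite limits in these categories are the usual ones followed by $\tau_m$.
Their mapping spaces are $r$-truncated for some $r$ depending only on $\ell$ and
$m$. We have $\tau_mY\in\cC_\ell(A)$ for some $\ell$. As $A_\lambda$ is
noetherian, the objects of $\cC_\ell(A_\lambda)$ are locally afp. We claim that
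$$\varinjlim\cC_\ell(A_\lambda)\to\cC_\ell(A)$$
is an equivalence.

Mapping spaces are computed by a smooth affine hypercovering of the source. As
they are $r$-truncated, only finitely many of its terms matter. This gives full
faithfulness. Smoothness of a morphism also descends to a finite stage. Indeed,
it is tested on finitely many affine charts, and a smooth algebra is determined
by its classical truncation, which descends to a smooth algebra.

We prove essential surjectivity by induction on $\ell$. For $\ell=-1$, the
objects are the compact $m$-truncated algebras. These are retracts of finite
colimits of polynomial algebras in finitely many variables, and they descend.
For $\ell\geq0$, choose a smooth affine atlas $U_0$. Its \v{C}ech nerve
$U_\bullet$ is a groupoid in $\cC_{\ell-1}(A)$ with smooth face maps.

In the presence of the groupoid conditions, the fibers of the $j$th matching map
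of a simplicial object are path spaces of the fibers of the $(j-1)$st. The
matching maps are thus equivalences for $j\geq N:=r+3$. Restriction and
coskeleton therefore identify groupoids with $N$-truncated simplicial objects
satisfying the groupoid conditions. These are finite data. By induction,
$U_\bullet$ descends to a groupoid in some $\cC_{\ell-1}(A_\lambda)$ with smooth
face maps. Fiber products along smooth morphisms need no truncation, so this is
a smooth groupoid of stacks. Its quotient is
$\ell$-geometric~\cite[Prop.~1.3.4.2]{hag} and descends the given object. This
proves the claim.

By the claim, $\tau_mY$ and its morphism to $\tau_mW$ descend to a morphism
$Y_\lambda\to\tau_mW_\lambda\to W_\lambda$. The classical stack $Y^\cl$ descends
to a finitely presented algebraic stack with affine stabilizers,
by~\cite[App.~B]{rydh-approx} and~\cite[Thm.~2.8]{hr-groups}. By full
faithfulness for $m=0$, this model agrees with $Y_\lambda^\cl$ for large
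$\lambda$. Then $Y_\lambda\in\Stk(W_\lambda)$.
\end{proof}


\end{document}
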